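\documentclass[11pt,leqno]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{assu}[theo]{Assumption}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbf R}
\newcommand{\les}{\lesssim}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\bmm}{\mathbf m}\newcommand{\bn}{\mathbf n}\newcommand{\bg}{\mathbf g}
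\newcommand{\bu}{\mathbf u}\newcommand{\bc}{\mathbf c}\newcommand{\be}{\mathbf e}
\newcommand{\bL}{\mathbf L}
\newcommand{\sB}{\mathsf B}\newcommand{\sW}{\mathsf W}\newcommand{\sF}{\mathsf F}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf s}\newcommand{\fa}{\mathfrak a}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Bilinear estimates and the Cauchy problem\\ for gravity water waves at the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the gravity water waves equations are locally well posed in the Besov space which is critical for the scaling, for data of any size and over any bottom, as soon as the dimension $d$ of the free surface is at least $3$. For $d=2$ we need $(\sqrt{89}-9)/8$ derivatives above scaling, and for $d=1$ anything more than $3/20$. In all cases uniqueness holds without any auxiliary space-time condition.

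The quadratic terms are removed by normal forms with variable coefficients. The cubic terms are then controlled by weighted $L^2$ estimates, proved without loss of derivatives from a virial identity for pairs of waves.
\end{abstract}

\section{Introduction}

The subject of this paper is the motion, under gravity, of an incompressible irrotational fluid lying between a fixed bottom and a free surface $\Sigma=\{y=\eta(t,x)\}$, $x\in\R^d$. We ask how rough the initial state may be if it is still to determine the motion.

Let $\psi$ and $v=(V,B)$ be the traces on $\Sigma$ of the velocity potential and of the velocity. Alazard, Burq and Zuily \cite{ABZ} solved the Cauchy problem for data of any size, over any bottom, when $\eta,\psi\in H^{s+1/2}$, $v\in H^s$ and $s>1+d/2-\mu$. Their gain is $\mu=1/24$ if $d=1$ and $\mu=1/12$ if $d\ge2$. The index given by the scaling is $s_c=(d+1)/2$, which corresponds to $\mu=1/2$. Our result, stated in full in Section~\ref{S:main}, is the following.

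\begin{theo*}
Assume the Taylor sign condition. The Cauchy problem is well posed, with unconditional uniqueness, for $\eta_0,\psi_0\in B^{s_c+1/2}_{2,1}$ and $v_0\in B^{s_c}_{2,1}$ if $d\ge3$. The same holds for $\eta_0,\psi_0\in H^{s+1/2}$ and $v_0\in H^s$ if
$$
s>s_c\quad(d\ge3),\qquad s\ge s_c+\frac{\sqrt{89}-9}{8}\quad(d=2),\qquad s>s_c+\frac3{20}\quad(d=1).
$$
\end{theo*}

\begin{rema}
\begin{itemize}
\item For $d\ge3$ the surface is merely $C^1$ and the velocity is merely $C^{1/2}$. No larger space $B^{s+1/2}_{2,q}$ consists of Lipschitz functions, so this is the end of the scale for a theory of Lipschitz graphs.
\item For $d\le2$ we do not reach the scaling, and we do not claim that the thresholds are optimal. The number $\sigma=(\sqrt{89}-9)/8=0.054\ldots$ is the positive root of $(\frac34+\sigma)(3+2\sigma)=\frac52$.
\end{itemize}
\end{rema}

\subsection{Equations and assumptions on the fluid domain}

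The fluid occupies $\Omega(t)=\{(x,y)\in\mathcal O:\ y<\eta(t,x)\}$, where $\mathcal O$ is open and connected. The only hypothesis on the bottom is that, for some $h_0>0$,
\begin{equation}\label{strip}
\{(x,y):\ y>\eta(x)-h_0\}\subset\mathcal O .
\end{equation}
(That $\mathcal O$ contains the region above $\Sigma$ is a normalization.) Let $\phi$ be the variational harmonic extension of $\psi$, with the Neumann condition on the bottom \cite{ABZ1,ABZ3}. Put $\bn=(-\nabla\eta,1)$ and $G(\eta)\psi=\partial_\bn\phi|_\Sigma$. The equations are
\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi=B\,\partial_t\eta-g\eta-\tfrac12|v|^2,
\end{equation}
where $v$ is determined by
\begin{equation}\label{BV}
B-V\cdot\nabla\eta=G(\eta)\psi,\qquad V+B\nabla\eta=\nabla\psi .
\end{equation}
The pressure is $P=\phi_1-gy-\frac12|\nabla_{x,y}\phi|^2$, where $\phi_1$ is the harmonic extension of $g\eta+\frac12|v|^2$. Hence the Taylor coefficient $a=-\partial_yP|_\Sigma$ is given by
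\begin{equation}\label{taylor}
\fa:=a|\bn|^2=g+v\cdot\partial_\bn v-G(\eta)\big(g\eta+\tfrac12|v|^2\big),\qquad
\partial_\bn v_j=\sum_i(\bn_i\partial_j-\bn_j\partial_i)v_i ,
\end{equation}
in which only tangential derivatives occur. With $D_t=\partial_t+V\cdot\nabla$, smooth solutions satisfy
\begin{equation}\label{Dt}
D_t\eta=B,\qquad D_tv=a\bn-ge_y .
\end{equation}

We use three known facts.
\begin{itemize}
\item[(F1)] $G(\eta)$ is bounded from $H^{1/2}$ to $H^{-1/2}$, and is a locally Lipschitz function of $\eta\in W^{1,\infty}$ for this norm \cite{ABZ}.
\item[(F2)] An $H^\infty$ datum with \eqref{strip} and $\inf a>0$ has a unique local $H^\infty$ solution, which depends on the datum in a Lipschitz way with the loss of one derivative \cite{ABZ3}. It continues as long as these two conditions hold uniformly and $(\eta,\psi,v)$ is bounded in $H^{s+1/2}\times H^{s+1/2}\times H^s$ for one $s>1+d/2$ \cite{dP}.
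\item[(F3)] If smooth $\eta,\psi$ depend on a parameter, the derivative of $\phi$ is the harmonic extension of $\varphi=\dot\psi-B\dot\eta$, and that of $G(\eta)\psi$ is $G(\eta)\varphi-\dv(V\dot\eta)$ \cite{La,ABZ1,ABZ2}. So, with $\zeta=\dot\eta$, the linearized equations are
\begin{equation}\label{lin}
\partial_t\zeta+\dv(V\zeta)=G(\eta)\varphi,\qquad D_t\varphi+a\zeta=0 .
\end{equation}
\end{itemize}

\subsection{Regularity thresholds}

Energy estimates give well-posedness for $s>s_c+1/2$ \cite{ABZ3}, and Strichartz estimates give the gain of \cite{ABZ}. Ai \cite{Ai1,Ai2} raised this gain to $\mu=1/8$ for $d=1$ and $\mu=1/5$ for $d\ge2$, still for large data and general bottoms.

More is known for small data in infinite depth. For $d=1$, Ai, Ifrim and Tataru \cite{AIT} reached $s=s_c+1/4$ with their balanced cubic energy estimates. The work closest to ours is that of Ifrim, Pineau and Tataru \cite{IPT}. For data which are small in the homogeneous critical Besov space, they prove well-posedness for $s\ge s_c+1/12$ if $d=2$, for $s>s_c$ if $d=3$, and in the critical Besov space if $d\ge4$. Their rough solutions are unique as limits of smooth ones. They are also global, a question which we do not consider.

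Compared with these local results, our theorem needs neither smallness nor infinite depth, and its uniqueness is unconditional. Its range is larger for $d=1,2,3$, even for small data. In particular it includes the critical space for $d=3$.

\subsection{Main result}\label{S:main}

Let $\mathcal H^s_q$ be the set of the states $U=(\eta,\psi)$ which satisfy \eqref{strip} for some $h_0$ and for which $(\eta,\psi,v)\in B^{s+1/2}_{2,q}\times B^{s+1/2}_{2,q}\times B^s_{2,q}$. It carries the distance of this product. Recall that $B^s_{2,2}=H^s$. Put $\cE=\mathcal H^{s_*}_{q_*}$, where $s_*=s_c+\sigma$ and
$$
\sigma=0,\ q_*=1\quad(d\ge3),\qquad \sigma=\tfrac{\sqrt{89}-9}8,\ q_*=2\quad(d=2),\qquad \tfrac3{20}<\sigma\le\tfrac16,\ q_*=2\quad(d=1).
$$
We shall see in Lemma~\ref{L:dense} that $a$ is a bounded continuous function for each state in $\cE$.

\begin{theo}\label{main}
Let $d\ge1$, and let $\cF$ be either $\cE$ or $\mathcal H^s_2$ with $s>s_*$. Let $U_0\in\cE$ satisfy \eqref{strip} and $\inf a_0>0$. There exist $T>0$ and a neighborhood $\mathcal U$ of $U_0$ in $\cE$ with the following properties.
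\begin{enumerate}
\item For each datum in $\mathcal U$, the system \eqref{WW} has exactly one solution in $C^0([0,T];\cE)$.
\item On $[0,T]$ this solution satisfies \eqref{strip} with $h_0/2$, and $a\ge\frac12\inf a_0$.
\item The flow map is continuous from $\mathcal U\cap\cF$, with the distance of $\cF$, to $C^0([0,T];\cF)$.
\item Any two of these solutions satisfy $\sup_t\|U(t)-U'(t)\|_{L^2}\le C\|U(0)-U'(0)\|_{H^{1/2}}$.
\end{enumerate}
\end{theo}

\subsection{Paradifferential reduction and bilinear estimates}

At this regularity $\nabla V$ is not in $L^1_tL^\infty_x$. However, the dispersion relation has no three-wave resonance, so quadratic terms can be removed by normal forms \cite{Sh}. One must arrange that the cubic terms are balanced, as in \cite{AIT}, and bound them by bilinear $L^2$ estimates of interaction Morawetz type \cite{CKSTT}. This general scheme is due to Ifrim and Tataru \cite{IT}, and for water waves to \cite{IPT}. We use no result of these papers. The points which allow us to go further are these.
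\begin{itemize}
\item We test Green's formula against explicit harmonic functions, in the spirit of \cite{AFM}. This gives a second order paralinearization for large slopes, in which the bottom is negligible (Section~\ref{S:DN}).
\item We straighten the oscillating part of $V$ by an ordered product over the frequencies. As with Wu's change of variables \cite{Wu}, the remaining transport is quadratic (Section~\ref{S:red}).
\item For two waves with nearby frequencies, the normal form is unbounded, and we truncate its amplitude. For $d=3$, a suitable level of truncation and an orthogonality argument remove a logarithmic loss. For $d\le2$ we gain from the fact that a force acting equally on both waves does not change their relative frequency (Section~\ref{S:bil}).
\end{itemize}
A threshold which also comes from an estimate for pairs of waves appears in \cite{SMCF}, for the skew mean curvature flow. Section~\ref{S:calc} sets up the calculus, and Theorem~\ref{main} is proved in Section~\ref{S:cauchy}.

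\section{Weighted paradifferential calculus}\label{S:calc}

\subsection{The weights}

The letters $\kappa,\lambda,\mu,\nu,\ell$ now range over $1,2,4,\dots$. We write $f=\sum f_\nu$, $f_\nu=\Delta_\nu f$, for the Littlewood--Paley decomposition, $S_\nu$ for its partial sums, and $\tilde\Delta_\nu$ for a wider projection. The norm of $L^2([0,T]\times\R^d)$ is $\|\cdot\|$.

Fix a small $\delta\le1/100$. A positive sequence is \emph{slowly varying} if $2^{-\delta}\le c_{2\nu}/c_\nu\le2^\delta$. The \emph{envelope} of a nonnegative sequence $(d_\nu)$ is $\sum_\mu\min(\mu/\nu,\nu/\mu)^\delta d_\mu$. It is slowly varying and has a comparable $\ell^q$ norm \cite{Tao}.

Let $\bmm_\nu=(\nu\eta_\nu,\nu^{1/2}v_\nu)$ and $\omega_\mu(x)=\mu^d\jp{\mu x}^{-d-\delta}$. The local steepness of the waves at the scale $1/\mu$, and the weight of our estimates, are defined by
\begin{align*}
\beta_\mu^2&=\mu^{-9/10}+\sum_{\nu\le\mu}(\nu/\mu)^{9/10}\,\omega_\nu*|\bmm_\nu|^2+\sum_{\nu>\mu}(\nu/\mu)^\delta\,\omega_\mu*|\bmm_\nu|^2,\\
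W_\lambda&=\sum_{\mu\le\lambda}\mu^{1/2}\beta_\mu^2+\sum_{\nu>\lambda}\nu^{1/2}(\nu/\lambda)^{1/4}\,\omega_\lambda*\beta_\nu^2 .
\end{align*}
We put $\|w\|_{X_\lambda}=\|w\|_{L^\infty L^2}+\|W_\lambda^{1/2}w\|$ and $\|f\|_{Y_\lambda}=\|W_\lambda^{-1/2}f\|$.

Fix $U_0$ as in Theorem~\ref{main}, a slowly varying $c^0\in\ell^{q_*}$ with $c^0_1\ge1$, and a large integer $N_0$. Until Section~\ref{S:cauchy} we work under the following hypothesis.

\begin{assu}\label{A}
$(\eta,\psi)$ is an $H^\infty$ solution on $[0,T]$, $T\le1$, and for all $t$
$$\|\psi-\psi_0\|_{H^1}+\|\eta-\eta_0\|_{W^{1,\infty}}+\|a-a_0\|_{L^\infty}\le\varepsilon .$$
For some slowly varying $c\ge c^0$ with $\|c-c^0\|_{\ell^{q_*}}\le\varepsilon$,
\begin{align}
\|\bmm_\nu\|_{L^\infty L^2}&\le\nu^{-d/2-\sigma}c_\nu,\label{A1}\\
\|W_\nu^{1/2}\bmm_\nu\|&\le\nu^{-d/2-\sigma}c_\nu.\label{A2}
\end{align}
\end{assu}

Constants may depend on $U_0,c^0,N_0$, but not on the solution, on $\varepsilon$ or on $T$. We write $o(1)$ for a quantity which tends to $0$ as the frequency at hand tends to infinity and $\varepsilon,T$ tend to $0$. Thus $c_\mu$ and $\sum_{\nu\ge\mu}\nu^{-\sigma}c_\nu$ are $o(1)$. The bound \eqref{A2} is not used before Section~\ref{S:bil}.

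For $\mu\le\nu$ we have $\omega_\mu*\omega_\nu\les\omega_\mu\le(\nu/\mu)^\delta\omega_\nu$, and $\omega_\mu*|\bmm_\nu|^2\le(\mu/\nu)^d\nu^{-2\sigma}c_\nu^2$. Summing geometric series, we get for $\mu\le\nu$
\begin{gather}
|\bmm_\mu|\les\beta_\mu\les\mu^{-\sigma}c_\mu,\qquad 1\les W_\mu\les\mu^{1/2}c_\mu^2,\qquad \beta_\mu^2\les(\nu/\mu)^{9/10}\beta_\nu^2,\label{B1}\\
\omega_\mu*\beta_\nu^2\les\min\big((\mu/\nu)^\delta\beta_\mu^2,\ (\mu/\nu)^{9/10}c_\mu^2\big),\qquad
\sum_{\kappa\ge\mu}\kappa^{1/2}\omega_\mu*\beta_\kappa^2\les\min(\mu^{1/2}\beta_\mu,W_\mu).\label{B2}
\end{gather}
For the last bound, note that $\omega_\mu*|\bmm_\kappa|^2\les(\mu/\kappa)^{(d+\delta)/2}\beta_\mu$. Also $\beta_\mu\sim\beta_{2\mu}$ and $W_\mu\sim W_{2\mu}$. These inequalities justify the dyadic summations below, and we mostly use them without comment.

At frequency $\mu$, let $f^*$ be the convolution of $|f|$ with $\mu^d\jp{\mu x}^{-M'}$. The exponent $M'$ is very large and may decrease finitely many times. Between two points $x,x'$, the weights $\beta_\mu^2$ and $W_\mu$ vary at most by a factor $C\jp{\mu(x-x')}^{d+1}$, so they can be moved across the star. An operator $E$ is $O(\beta_\mu)$ if $|Ef|\les\beta_\mu f^*$, and likewise for other weights. From \eqref{B2}, the definition of $W$ and the Cauchy--Schwarz inequality,
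\begin{align}
\mu^{1/4}\|\beta_\mu w^*\|+c_\mu^{-1}\|\beta_\mu w^*\|_{L^\infty L^2}&\les\min(1,\nu/\mu)^{1/8}\|w\|_{X_\nu}\quad\text{(star at frequency $\nu$)},\label{P1}\\
\omega_\lambda*|\beta_\nu f|&\les(\lambda/\nu)^{1/8}\min(c_\lambda,\nu^{-1/4}W_\lambda^{1/2})\,(\omega_\lambda*|f|^2)^{1/2}\quad(\nu\gtrsim\lambda).\label{P2}
\end{align}

\subsection{Symbolic calculus}

At frequency $\mu$ we write $f^\flat=S_{\epsilon_1\mu}f$, $f^\sharp=f-f^\flat$ and $\tau_hf=f(\cdot+h/\mu)$. A \emph{cutoff} $\Pi$ is a multiplier $\chi(D/\mu)$ with $\chi\in C_c^\infty(\R^d\setminus0)$, and $\tilde\Pi$ is a wider one. Only finitely many annuli occur, and the dyadic constant $\epsilon_1$ is small compared with all their margins.

Let $\cS^j$ be the space of the $f$ such that $|f_\mu|\les\mu^{j/2}\beta_\mu$ for all $\mu$. Then $v\in\cS^{-1}$, $\nabla\eta\in\cS^0\subset L^\infty$ and $\nabla v\in\cS^1$.

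\begin{lemm}\label{L:prod}
Let $f\in\cS^i$, $f'\in\cS^j$ with $i,j\ge-1$. Let $m\in\cS^0$, and let $F$ be smooth.
\begin{enumerate}
\item[(i)] $|\nabla f^\flat|\les\mu^{1+i/2}\beta_\mu$. If $i\le0$, then $(|f-f^\flat(x)|^2)^*(x)\les\mu^i\beta_\mu^2(x)$. For $i=0$, this bound on the mean oscillation characterizes $\cS^0$ among bounded functions.
\item[(ii)] $(ff')^\flat-f^\flat f'^\flat$ and $\Delta_\mu(ff')-f^\flat f'_\mu-f'^\flat f_\mu$ are $O(\mu^{(i+j)/2}\beta_\mu^2)$ if $i+j\le0$. They are $O(\min(\mu^{1/2}\beta_\mu,W_\mu))$ if $i+j=1$. In particular $\cS^0\cS^1\subset\cS^1$.
\item[(iii)] $F(m)\in\cS^0$, and $F(m)^\flat-F(m^\flat)$ and $\Delta_\mu F(m)-F'(m)^\flat m_\mu$ are $O(\beta_\mu^2)$.
\end{enumerate}
\end{lemm}
\begin{proof}
Part (i) follows from Bernstein's inequality and \eqref{B1} for $f^\flat$, and from \eqref{B2} for $f^\sharp$. In (ii), a factor of frequency $\ll\mu$ appears only in a commutator, where (i) applies. The other terms are $O(\sum_{\nu\ge\mu}\nu^{(i+j)/2}\omega_\mu*\beta_\nu^2)$. For (iii), expand $F$ at $m^\flat(x)$ and use (i).
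\end{proof}

A \emph{coefficient} is an $m\in\cS^0$ such that $D_tm\in\cS^1$. Smooth functions of coefficients are coefficients. So is $\nabla\eta$, since $D_t\partial_j\eta=\partial_jB-\partial_jV\cdot\nabla\eta$. If $\bc$ is a finite family in $\cS^0$ and $\sy(\bc,\xi)=\int\check\sy(\bc,h)e^{ih\cdot\xi}dh$ is smooth and supported in $|\xi|\sim1$, we set
$$\Op(\sy)=\int\check\sy(\bc,h)^\flat\,\tau_h\,dh .$$
Other symbols are first multiplied by an even cutoff equal to $1$ on a large annulus, and also by $\mu^j$ if they are homogeneous of degree $j$.

Thus $\Op(\sy)$ is a \emph{superposition} of operators $m^\flat\tau_h$. By this we mean an integral with a weight which decays fast in $h$, so that estimates with polynomial growth in $h$ pass to it. Let $D_\mu=\partial_t+V^\flat\cdot\nabla$. Applying Lemma~\ref{L:prod} to $m^\flat\tau_h$, we see that
\begin{equation}\label{calc1}
\Op(\sy)\Op(\sy')-\Op(\sy\sy'),\qquad \Op(\sy)^*-\Op(\bar\sy),\qquad \mu^{-1/2}[D_\mu,\Op(\sy)]\qquad\text{are }O(\beta_\mu).
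\end{equation}
For the last one, $\bc$ must consist of coefficients.

\subsection{Waves and normal forms}\label{S:waves}

Let $\Lambda=(|\bn|^2|\xi|^2-(\nabla\eta\cdot\xi)^2)^{1/2}$ and $\gamma=\sqrt{a\Lambda}$. Then $\gamma=(\bg\xi\cdot\xi)^{1/4}$ for a uniformly positive matrix $\bg$, which is a coefficient by Proposition~\ref{P:taylor} below. At frequency $\mu$, put
$$\Gamma=\Op(\gamma),\qquad \cD^\pm=D_\mu\pm i\Gamma .$$
This subsection uses only that $V\in\cS^{-1}$, that $\bg$ is a uniformly positive coefficient, and the properties of the weights. We shall also apply it in other coordinates. Let $(e_\nu)$ be a positive sequence with $e_{2\nu}\sim e_\nu$.

\begin{defi}\label{D:wave}
In (i) and (iii), all functions have their spectrum in an annulus $|\xi|\sim\mu$.
\begin{enumerate}
\item[(i)] A \emph{wave} of sign $\pm$ is a $p$ with $|p|\les\beta_\mu$ and $|\cD^\pm p|\les\mu^{1/2}\beta_\mu^2$. The class $\cP_\mu$ consists of the sums of two waves and of a remainder $O(\beta_\mu^2)$. A coefficient $m$ is \emph{admissible} if $m_\mu\in\cP_\mu$ for all $\mu$.
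\item[(ii)] $r\in\cR_\mu$ means that $\|r\|\les\mu^{-1/4}e_\mu$ and $\|r\|_{L^\infty L^2}\les c_\mu e_\mu$. Then $\|r\|_{X_\mu}\les c_\mu e_\mu$.
\item[(iii)] $\cW_\mu$ consists of the sums $w^++w^-+r$, where $\|w^\pm\|_{X_\mu}\les e_\mu$, and $\mu^{-1/2}\cD^\pm w^\pm$ and $r$ belong to $\cR_\mu$.
\item[(iv)] $f$ is \emph{removable} at frequency $\lambda$, written $f\equiv0$, if for every cutoff $\Pi$
\begin{equation}\label{rem}
\lambda^{-1/2}\Pi f\in\cR_\lambda\qquad\text{and}\qquad \|\Pi f-\cD^+N\|_{Y_\lambda}\les e_\lambda
\end{equation}
for some $N\in\cR_\lambda$ with spectrum in $|\xi|\sim\lambda$.
\end{enumerate}
\end{defi}

For bounded $\mu$, including $\mu=1$, everything may be put in the remainders. By \eqref{calc1}, these classes are stable under $\Op(\sy)$ when $\bc$ consists of coefficients. By Lemma~\ref{L:prod}, smooth functions of admissible coefficients are admissible. In \eqref{rem} one may modify $\cD^+$ by $O(\lambda^{1/2}\beta_\lambda)$.

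We say that $f$ is removable \emph{with size} $E$ if the definition holds with $E$ in place of $e_\lambda$. By \eqref{P1} and \eqref{P2}, the following \emph{cubic} terms are removable with $N=0$:
\begin{itemize}
\item $O(W_\lambda)w$ with $\|w\|_{X_\lambda}\les e_\lambda$, and $O(\lambda^{1/2}\beta_\lambda)r$ with $r\in\cR_\lambda$, both with size $e_\lambda$;
\item any function bounded by $\lambda^{1/2}\omega_\lambda*(\bar\beta^2w^*)$, where $\bar\beta=\sum_{\kappa\ge\epsilon_1\lambda}\beta_\kappa$ and $w$ has frequency $\nu$, with size $\min(1,\nu/\lambda)^{1/8}\|w\|_{X_\nu}$.
\end{itemize}
The next two results, on quadratic terms, are proved in Appendix~\ref{S:app}.

\begin{lemm}\label{L:NF}
Let $1<\mu\les\lambda$ with $\lambda$ large, let $\Pi$ be a cutoff at frequency $\lambda$, and let $\iota_0,\iota_1,\iota_2$ be signs. Put $\Omega_0=\mu^{1/2}$ if $\iota_0=\iota_2$, and $\Omega_0=\lambda^{1/2}$ otherwise. There is a bilinear operator $N$, acting at fixed time, such that for all $f,w$ with spectra in $|\xi|\sim\mu$ and $|\xi|\sim\lambda$ one has $|N(f,w)|\les f^*w^*$ and
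$$
\Omega_0\,\Pi(fw)=\cD^{\iota_0}N(f,w)-N(\cD^{\iota_1}f,w)-N(f,\cD^{\iota_2}w)+O(\lambda^{1/2}\beta_\lambda f^*w^*).
$$
\end{lemm}

\begin{prop}\label{P:rem}
Let $p_\mu\in\cP_\mu$ and $w_\nu\in\cW_\nu$. The following terms are removable at frequency $\lambda$.
\begin{enumerate}
\item[(a)] $\sum_{\mu\les\lambda}\mu\lambda^{-1/2}p_\mu w_\lambda$ and $\sum_{\mu\les\lambda}\mu^{1/2}p_\mu w^-_\lambda$, with size $e_\lambda$.
\item[(b)] $\lambda^{1/2}p_{\nu'}w_\nu$ for $\nu'\sim\nu\gtrsim\lambda$, with size $(\lambda/\nu)^{1/8}e_\nu$.
\item[(c)] $\mu^{1/2}p_\lambda w_\mu$ for $\mu\les\lambda$, with size $(\mu/\lambda)^{1/8}e_\mu$.
\item[(d)] $\lambda^{1/2}(\Op(\sy)\Op(\sy')-\Op(\sy\sy'))w_\lambda$ and $\lambda^{1/2}(\Op(\sy)^*-\Op(\bar\sy))w_\lambda$, with size $e_\lambda$, if $\bc$ is admissible.
\end{enumerate}
For these terms, the first condition in \eqref{rem} requires only $|p_\mu|\les\beta_\mu$ and $\|w_\nu\|_{X_\nu}\les e_\nu$.
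\end{prop}

\section{Estimates for the Dirichlet--Neumann operator}\label{S:DN}

\subsection{Green's formula}

Let $\phi_f$ be the harmonic extension of $f$, and let $\Omega'=\{\eta-h_0/2<y<\eta\}$. Then
\begin{equation}\label{rellich}
\|G(\eta)f\|_{L^2}\les\|f\|_{H^1},\qquad \|\phi_f\|_{L^2(\Omega')}\les\|f\|_{L^2}.
\end{equation}
The first bound is Rellich's identity, obtained with the multiplier $\chi(y-\eta)\partial_y$. The same identity gives $\|\partial_\bn w\|_{L^2}\les\|F\|_{L^2}$ for the variational solution of $\Delta w=F$, $w|_\Sigma=0$, when $F$ is supported in $\Omega'$. The second bound follows by duality. The constants depend only on $h_0$ and $\|\nabla\eta\|_{L^\infty}$, so by (F1) the first bound extends to all surfaces in $\cE$.

Let $\Phi(h,y)$ be the derivative $\partial_y^M$ of the Newtonian potential of $\R^{d+1}$ with pole $(0,1)$, where $M\gg N_0$. For a derivative $K$ of $\Phi$, and $\mu$ so large that $\mu|\eta^\sharp|\le1/4$, set
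$$
\cG[K]f(x)=\int K\big(h,\mu(\tau_h\eta-\eta^\flat)(x)\big)\,\tau_hf(x)\,dh .
$$
The argument of $K$ stays at a distance $\gtrsim\jp h$ from the pole. There $K$ and its derivatives are $O(\jp h^{-M})$.

Let $u$ be harmonic in $\Omega'$. Apply Green's formula to $u$ and to the rescaled function $\partial_y\Phi$, cut off at a depth $\sim h_0$. Since $\partial_\bn\partial_yH=-\dv(\nabla_xH|_\Sigma)$ for every harmonic $H$, we obtain
\begin{equation}\label{green}
\cG[\partial_y\Phi]\,\partial_\bn u-\cG[\nabla_h\Phi]\cdot\nabla(u|_\Sigma)=O\big(\mu^{-M}\|u\|_{L^2(\Omega')}\big)\quad\text{in }L^2\cap L^\infty .
\end{equation}

The symbol of $\cG[K]$ is $\hat K=\int K(h,h\cdot\nabla\eta)e^{ih\cdot\xi}dh$. The corresponding integral for the Newtonian potential is a harmonic function of the pole, which decays away from the plane $y=h\cdot\nabla\eta$. Hence $\hat\Phi=C\Lambda^{-1}A^Me^{-A}$ does not vanish for $\xi\neq0$, and $\widehat{\partial_yK}=A\hat K$, $\widehat{\nabla_hK}=A\be\hat K$, where
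\begin{equation}\label{Ae}
A=\frac{\Lambda-i\nabla\eta\cdot\xi}{|\bn|^2},\qquad \be=-\nabla\eta-\frac{i\xi}A,\qquad \be\cdot\be=-1,\qquad \be\cdot i\xi=\Lambda .
\end{equation}

We expand the kernel around the tangent plane. Put $K_j=(\partial_y^jK(h,h\cdot\nabla\eta))^\flat$ and $\varrho=\int_0^1h\cdot(\tau_{t'h}\nabla\eta^\flat-\nabla\eta^\flat)\,dt'$. Taylor's formula and Lemma~\ref{L:prod} give
\begin{equation}\label{kernel}
K\big(h,\mu(\tau_h\eta-\eta^\flat)\big)=K_0+K_1(\varrho+\mu\tau_h\eta^\sharp)+K_2,\qquad |K_2|+|\nabla_hK_2|\les\jp h^{-M'}\tau_h\bar\beta^2,
\end{equation}
where $K_2$ denotes the remainder and $\bar\beta=\sum_{\kappa\ge\epsilon_1\mu}\beta_\kappa$. Integrating by parts once when $\nu>\mu$, we get
\begin{equation}\label{K2}
\Big|\int K_2\,\tau_hf_\nu\,dh\Big|\les\min(1,\mu/\nu)\,\omega_\mu*(\bar\beta^2f_\nu^*).
\end{equation}
Let $f\in\cS^j$ with $j\in\{0,1\}$. The terms containing $K_2$, $\varrho$ or $\eta^\sharp f^\sharp$ are then of second order, and
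\begin{equation}\label{Gpt}
\Pi\cG[K]f=\Pi\Op(\hat K)f+\Pi\Op(\widehat{\partial_yK})(\mu\eta f^\flat)+O\big(\mu^{j/2}\beta_\mu^2\|f\|_{\cS^j}\big).
\end{equation}
For $j=1$ the middle term can be put in the error. Now take $u=\partial_y\phi$ in \eqref{green}, for which $u|_\Sigma=B$ and $\partial_\bn u=-\dv V$. Dividing by the symbol with the help of \eqref{calc1}, we find
\begin{equation}\label{CR}
\dv V_\mu+\Op(\Lambda)B_\mu=O(\mu^{1/2}\beta_\mu^2).
\end{equation}

\subsection{Estimates for the Taylor coefficient}

\begin{prop}\label{P:taylor}
The function $a$ is a coefficient, and $a_\mu=\mu\Op(\sy)\eta+O(\beta_\mu^2)$. Moreover, $D_ta$ is a finite sum of terms $F(\nabla\eta,a)\,n$ with $n\in\cS^1$, where each $n$ satisfies, at all frequencies $\mu$,
\begin{equation}\label{n}
\text{either}\quad n_\mu=\mu\Op(\sy)v+O(\mu^{1/2}\beta_\mu^2)\qquad\text{or}\quad n^\flat=O(W_\mu).
\end{equation}
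The symbols denoted by $\sy$ depend on $(\nabla\eta,a)$.
\end{prop}

\begin{proof}
Let $v_0$ be a constant vector and $\tilde v=v-v_0$. The function $u=P+\frac12|\nabla_{x,y}\phi-v_0|^2$ is harmonic. So, for a test function $H$ which vanishes below $\Omega'$,
\begin{equation}\label{Ga}
\int H\fa\,dx=\int\big(H\,\tilde v\cdot\partial_\bn v-\tfrac12|\tilde v|^2\partial_\bn H\big)dx+\int_\Omega u\,\Delta H .
\end{equation}
By \eqref{taylor} and \eqref{rellich}, $\fa-g$ and $\partial_y\phi_1|_\Sigma$ are bounded in $L^2$. Hence so are $\partial_tv$ and the trace of $\partial_t\phi_1$. By (F3) and \eqref{rellich}, $\partial_tu=\partial_t\phi_1+v_0\cdot\nabla_{x,y}\phi_1$ is bounded in $L^2(\Omega')$.

Fix a point $(t_0,x_0)$, and put $v_0=v^\flat(t_0,x_0)$. Let $H$ be the cut off kernel of $\cG[\Phi]$ at this point, translated in time with the velocity $v_0$. Then the last term in \eqref{Ga} and its time derivative are $O(\mu^{-M})$.

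\emph{Step 1: preliminary bounds.} Let $\mathbf r=(x,\eta)$. We write $\cJ_1$ and $\cJ_2$ for the coefficients of $d$-forms of the types $dv_i\wedge d\mathbf r^I$ and $dv_j\wedge dv_i\wedge d\mathbf r^I$. By \eqref{taylor}, $\partial_\bn v$ is a sum of terms $\cJ_1$, and $\cJ_1\in\cS^1$. The closed $(d-1)$-form $\alpha=dv_i\wedge d\mathbf r^I$ is in $\cS^1$, so that $\Delta_\nu(v_j\alpha)=v_j^\flat\alpha_\nu+O(\beta_\nu^2)$ at frequency $\nu$. Taking the exterior derivative gives $\cJ_2\in\cS^2$.

Let $\varpi=\mu^d\jp{\mu(x-x_0)}^{-M'}$. For $\nu>\mu$ we have, on $\Sigma$,
\begin{equation}\label{Hv}
\Delta_\nu(H\tilde v)=Hv_\nu+O(\mu^{1/2}\nu^{-1}\beta_\nu\varpi),\qquad
\Delta_\nu(\partial H\,\tilde v\otimes\tilde v)=O(\mu^{1/2}\nu^{-1/2}\beta_\nu\varpi).
\end{equation}
To see this at a point $x$, subtract from $\tilde v$ the constant $S_\nu\tilde v(x)$, and apply Lemma~\ref{L:prod}(i) to the difference. Up to powers of $\jp{\mu(x-x_0)}$, the constant is $O(\mu^{-1/2}\min(1,(\nu/\mu)^{1/2}\beta_\nu))$. It multiplies $\Delta_\nu H=O((\mu/\nu)(\beta_\nu+\mu/\nu)\varpi)$. We use \eqref{Hv} in the formula
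\begin{equation}\label{pair}
\int F\cJ=\int F\,S_\mu\cJ+\sum_{\nu>\mu}\int F_\nu\,\tilde\Delta_\nu\cJ .
\end{equation}

\emph{Step 2: the function $a$.} By \eqref{Hv} and \eqref{pair}, the right side of \eqref{Ga} is $O(\beta_\mu^2(x_0))$. So \eqref{Gpt} gives, for large $\mu$,
$$
\fa_\mu=-\fa^\flat\Op(A)\eta_\mu+O\big(\beta_\mu^2(1+\|\fa\|_{\cS^0})\big).
$$
The norm $\|\fa\|_{\cS^0}$ is finite, because the solution is smooth. The $L^2$ bound controls the frequencies below any fixed threshold. Those above it contribute $o(1)\|\fa\|_{\cS^0}$ to $\|\fa\|_{L^\infty}$. Hence $\|\fa\|_{\cS^0}\le C+\frac12\|\fa\|_{\cS^0}$, and the formula for $a_\mu$ follows from Lemma~\ref{L:prod}(iii). This step is at fixed time and uses no hypothesis on $a$.

\emph{Step 3: the time derivative.} Let $\dot\fa=\partial_t\fa+\dv(V\fa)$. The boundary terms in \eqref{Ga} are integrals of differential forms. We differentiate them along the particle paths, where $\dot{\mathbf r}=v$, $\dot v=a\bn-ge_y$ and $\dot H=\tilde v\cdot\nabla_{x,y}H$. We integrate by parts in the one term which contains $d\dot v$. At $t=t_0$, this expresses $\int H\dot\fa$, up to $O(\mu^{-M})$, as a sum of terms
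$$
\int H\,m\,\partial v,\qquad \int\partial H\,m\,\tilde v,\qquad \int\partial^2H\,m\,\tilde v^3,\qquad \int\partial H\,\tilde v^2\cJ_1,\qquad \int H\,\tilde v\,\cJ_2,
$$
where $m$ stands for polynomials in $(\nabla\eta,a)$.

The terms of the first type add up to $\cG[\Phi]n'$, with $n'=\sum m\,\partial v\in\cS^1$. In those of the second type, replace $m$ by $m^\flat(x_0)$ and the kernel by its part $K_0$. By the Cauchy--Schwarz inequality the error is $O(\mu^{1/2}\beta_\mu^2)$. After a cutoff in $x_0$, what remains has the form $\mu\Op(\sy)v$, with the same error. The third and fourth types are $O(\mu^{1/2}\beta_\mu^2)$, by \eqref{Hv} and \eqref{pair}. For the same reason the fifth type equals
$$
\cG[\Phi]\sum_{\nu>\mu}v_\nu\tilde\Delta_\nu\cJ_2+O(\mu^{1/2}\beta_\mu^2).
$$
Let $n''$ collect the sums $\sum_\nu v_\nu\tilde\Delta_\nu\cJ_2$, taken over all $\nu$. Each term is $O(\nu^{1/2}\beta_\nu^2)$, with spectrum in $|\xi|\les\nu$. By \eqref{B2}, $n''$ and its partial sums are bounded in $\cS^1$, and $n''^\flat=O(W_\mu)$. Now \eqref{Gpt} yields
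$$
\Delta_\mu(\dot\fa-n'-n'')=\mu\Op(\sy)v+O\big(\mu^{1/2}\beta_\mu^2(1+\|\dot\fa\|_{\cS^1})\big).
$$
The same differentiation of \eqref{Ga}, with a fixed test function, bounds each low frequency of $\dot\fa$, since $\nabla v\in L^2$. As in Step 2, we conclude that $\|\dot\fa\|_{\cS^1}\les1$. Finally, $D_ta-|\bn|^{-2}\dot\fa$ is a sum of terms $F(\nabla\eta,a)\partial v$.
\end{proof}

\subsection{The coefficients are waves}

\begin{prop}\label{P:waves}
We have $\bmm_\mu\in\cP_\mu$, so that $\nabla\eta$ and $a$ are admissible. For large $\mu$ there are real vector fields $\chi_\mu$ such that $\mu\chi_\mu$ is a sum of two waves and $D_\mu\chi_\mu=V_\mu+O(\mu^{-1/2}\beta_\mu^2)$.
\end{prop}
\begin{proof}
Let $Z=V_\mu+B_\mu\nabla\eta^\flat$ and $f=\Delta^{-1}\dv Z$. By \eqref{BV} and Lemma~\ref{L:prod}, $Z$ equals $\nabla(\psi_\mu-B^\flat\eta_\mu)$ up to $O(\mu^{-1/2}\beta_\mu^2)$. So $Z=\nabla f$ up to such an error. By \eqref{CR} and \eqref{calc1}, also $B_\mu-V_\mu\cdot\nabla\eta^\flat=\Op(\Lambda)f$ up to such an error. These two relations express $v_\mu$ in terms of $f$. Applying Lemma~\ref{L:prod} to \eqref{Dt}, we obtain
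$$
D_\mu\eta_\mu=\Op(\Lambda)f+O(\mu^{-1/2}\beta_\mu^2),\qquad D_\mu Z=-a^\flat\nabla\eta_\mu+O(\beta_\mu^2).
$$
Thus $D_\mu f=-a^\flat\eta_\mu+O(\mu^{-1}\beta_\mu^2)$, and $\mu(\eta_\mu\pm i\Op(\sqrt{\Lambda/a})f)$ are waves. This proves the first claim. Writing $\mu^{1/2}V_\mu=p^++p^-+O(\beta_\mu^2)$, take for $\chi_\mu$ the real part of $i\mu^{-1/2}\Op(1/\gamma)(p^+-p^-)$.
\end{proof}

\section{Paradifferential reduction}\label{S:red}

We treat the nonlinear and the linearized equations together.
\begin{itemize}
\item[(N)] $\bu_\nu=(\eta_\nu,\nu^{-1/2}v_\nu)$. Here $e_1\ge1$ and $2^{-N_0}\le e_{2\nu}/e_\nu\le2^{-3/2}$.
\item[(L)] $\bu_\nu=(\zeta_\nu,\nu^{1/2}\varphi_\nu)$, for a regular solution of \eqref{lin}. Here $e$ is slowly varying and $\|e\|_{\ell^2}\les e_1$.
\end{itemize}
In both cases we assume in this section that $\|\bu_\nu\|_{X_\nu}\les e_\nu$ for all $\nu$. We work at a large frequency $\lambda$.

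The computations of the next two subsections are to be read twice. On the first reading, $\equiv$ means only the first condition in \eqref{rem}, which requires nothing but the sizes of the factors. We deduce from it, in Lemma~\ref{L:sym}, that $\bu_\nu\in\cW_\nu$ for all $\nu$, and in case (L) that $\nu^{-1/2}\Delta_\nu G(\eta)\varphi\in\cW_\nu$. On the second reading, Proposition~\ref{P:rem} then applies in full.

\subsection{Paralinearization}

\begin{lemm}\label{L:G}
Let $f$ be a component of $\lambda^{-1}\nabla v$ in case (N), or of $(\nabla\varphi,G(\eta)\varphi)$ in case (L). Then
$$\cG[K]f\equiv\Op(\hat K)f+\Op(\widehat{\partial_yK})(\lambda\eta f^\flat).$$
In case (L) the last term is removable, and $G(\eta)\varphi\equiv\Op(\Lambda)\varphi$.
\end{lemm}
\begin{proof}
In case (L), admit for a moment that $\|\Delta_\nu G(\eta)\varphi\|_{X_\nu}\les\nu^{1/2}e_\nu$. We use \eqref{kernel}. The term with $\varrho$ is a superposition of terms of type (a) in Proposition~\ref{P:rem}. The term with $\eta^\sharp f^\sharp$ is a sum of terms of type (b). In case (L), $\lambda\eta^\sharp f^\flat$ is a sum of terms of type (c). By \eqref{K2}, the contribution of $K_2$ is cubic, with one exception: in case (N), the sizes are not summable over the frequencies of $f^\flat$.

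For that term we use $f^\flat=O(\lambda^{-1/2}\beta_\lambda)$. Setting $\eta^\sharp=0$ in $K_2$ changes it by $O(\jp h^{-M'}\tau_h(\lambda\bar\beta|\eta^\sharp|))$, which gives a cubic term. What is left of $K_2$ differs from $K(h,y_h)$, $y_h=\lambda(\tau_h\eta^\flat-\eta^\flat)$, by a function of small spectrum. So it suffices to show that $\lambda^{-1}\Pi K(h,y_h)\in\cR_\lambda$, with decay in $h$.

Write $\Pi$ as a sum of operators $\Pi'(\lambda^{-1}\partial)^{N_0+2}$, and apply the chain rule. We obtain products of derivatives of $K$ and of $y_h$. Let $\mu$ be the highest frequency among the latter factors. If there are at least two of them, the product is $O((\mu/\lambda)^{N_0+2}\beta_\mu\,\mu\eta_\mu^*)$. If there is only one, then only $\tilde\Pi\partial_yK(h,y_h)=O(\beta_\lambda)$ contributes, and the same bound holds with $\beta_\lambda$. We conclude by \eqref{P1}, since $e_\mu\le(\lambda/\mu)^{N_0}e_\lambda$.

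The relation $G(\eta)\varphi\equiv\Op(\Lambda)\varphi$ follows from \eqref{green}, \eqref{Ae} and Proposition~\ref{P:rem}(d). Finally, let $C'$ be the best constant in the bound admitted above; it is finite. The first reading bounds the large frequencies by $C+o(1)C'$, and (F1) bounds the others. So $C'\les1$.
\end{proof}

We now introduce good unknowns, as in \cite{Al,AM}. In case (N), put $\zeta=\eta$ and $\tilde\varphi=\psi-B^\flat\eta$. In case (L), put $\tilde\varphi=\varphi+B^\sharp\zeta^\flat$.

\begin{prop}\label{P:para}
In both cases,
\begin{equation}\label{para}
\partial_t\zeta+\dv(V^\flat\zeta)\equiv\Op(\Lambda)\tilde\varphi,\qquad \lambda^{1/2}(D_\lambda\tilde\varphi+a^\flat\zeta)\equiv0 .
\end{equation}
Modulo $\cR_\lambda$, $\bu_\lambda$ is obtained from $(\zeta,\lambda^{1/2}\tilde\varphi)$ by an operator $\Op(\sy)$. Conversely, $\Pi(\zeta,\lambda^{1/2}\tilde\varphi)$ is obtained in this way from the $\bu_\nu$, $\nu\sim\lambda$.
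\end{prop}
\begin{proof}
\emph{Case (N).} Put $Z_0=B-V\cdot\nabla\eta^\flat+\eta\dv V^\flat$ and $Z=V+B\nabla\eta^\flat-\eta\nabla B^\flat$. Up to terms of small spectrum, \eqref{WW} and \eqref{BV} give exactly
\begin{gather*}
\partial_t\eta+\dv(V^\flat\eta)=Z_0-V^\sharp\cdot\nabla\eta^\sharp,\qquad \nabla\tilde\varphi=Z+B^\sharp\nabla\eta^\sharp,\\
D_\lambda\tilde\varphi+(g+D_\lambda B^\flat)\eta=\tfrac12(B^\sharp)^2-\tfrac12|V^\sharp|^2-B^\sharp V^\sharp\cdot(\nabla\eta^\flat+\nabla\eta^\sharp).
\end{gather*}
Multiply the last line by $\lambda^{1/2}$. The products of two high frequency factors are then of type (b), and the product of three is cubic. They carry extra factors of at most $\nu/\lambda$, which the decay of $e_\nu$ absorbs. Also $g+D_\lambda B^\flat=a^\flat+O(\beta_\lambda^2)$, by \eqref{Dt} and Lemma~\ref{L:prod}. This proves the second equation in \eqref{para}.

Next take $u=\partial_y\phi$ in \eqref{green}, apply Lemma~\ref{L:G}, and divide by the symbol $A\,\widehat{\partial_y\Phi}$. We get
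$$
\Op(i\xi/A)\cdot V+\Op(\Lambda/A)B+\eta\dv V^\flat+\Op(\be)\cdot(\eta\nabla B^\flat)\equiv0 .
$$
By \eqref{Ae}, $i\xi/A=-\be-\nabla\eta$ and $\Lambda/A=1-\be\cdot\nabla\eta$. So this reads $Z_0\equiv\Op(\be)\cdot Z\equiv\Op(\Lambda)\tilde\varphi$, which proves the first equation.

The relations for $Z_0$ and $Z$ also give the last claim, because $\lambda^{-1/2}\Pi(\eta\nabla v^\flat)\in\cR_\lambda$. For later use we record the part of this claim which holds at fixed time:
\begin{equation}\label{fixed}
\lambda^{-1/2}\|v_\lambda\|_{L^2}\les\lambda^{1/2}\|\tilde\Pi\tilde\varphi\|_{L^2}+c_\lambda e_\lambda .
\end{equation}
Its proof uses only \eqref{strip}, \eqref{A1}, $\|\psi\|_{H^1}\les1$ and $\|\bu_\nu\|_{L^2}\les e_\nu$.

\emph{Case (L).} The last claim holds because $\lambda^{1/2}\Pi(B^\sharp\zeta^\flat)\in\cR_\lambda$, by \eqref{P1}. Discarding terms of types (b) and (c) in \eqref{lin}, and using Lemma~\ref{L:G}, we have
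$$
\partial_t\zeta+\dv(V^\flat\zeta)\equiv\Op(\Lambda)\varphi-\zeta^\flat\dv V^\sharp,\qquad
\lambda^{1/2}(D_\lambda\varphi+a^\flat\zeta+a^\sharp\zeta^\flat)\equiv0 .
$$
The commutator $[\Op(\Lambda),\zeta^\flat]B^\sharp$ is of type (c). By \eqref{CR}, $\zeta^\flat(\dv V^\sharp+\Op(\Lambda)B^\sharp)$ is cubic. This gives the first equation. For the second, note that $D_\lambda\Pi B=\Pi a+O(\beta_\lambda^2)$, so it remains to see that $\lambda^{1/2}B^\sharp D_\lambda\zeta^\flat\equiv0$. The first equation at frequency $\mu$ gives $D_\mu\zeta_\mu\in\Op(\Lambda)\varphi_\mu+\mu^{1/2}\cR_\mu$, which produces terms of type (c). The sum of the $(D_\lambda-D_\mu)\zeta_\mu=O(\mu\sum_{\mu\le\kappa\le\lambda}\kappa^{-1/2}\beta_\kappa\zeta_\mu^*)$ belongs to $\lambda^{1/2}\cR_\lambda$, which produces a cubic term.
\end{proof}

\subsection{Symmetrization}

Let $L=D_\lambda+\frac12\dv V^\flat$, $\mathsf r=(a/\Lambda)^{1/4}$ and $u=\lambda^{1/4}(\Op(\mathsf r)\zeta+i\Op(1/\mathsf r)\tilde\varphi)$.

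\begin{lemm}\label{L:sym}
We have $(L+i\Gamma)u\equiv0$, for cutoffs supported where those in $\Op$ equal $1$.
\end{lemm}
\begin{proof}
On the first reading, \eqref{para} and \eqref{calc1} show that $\lambda^{-1/2}\cD^+u$ and $\lambda^{-1/2}\cD^-\bar u$ belong to $\cR_\lambda$. Modulo $\cR_\lambda$, the functions $\bu_\lambda$ and $\lambda^{-1/2}\Delta_\lambda G(\eta)\varphi$ have the form $\Op(\sy)u+\Op(\sy')\bar u$. So they belong to $\cW_\lambda$, as announced.

For the second reading, we compute
$$
[L,m^\flat\tau_h]=(D_\lambda m^\flat)\tau_h+m^\flat(V^\flat-\tau_hV^\flat)\cdot\nabla\tau_h+\tfrac12m^\flat(\dv V^\flat-\tau_h\dv V^\flat)\tau_h .
$$
Here $D_\lambda m^\flat=(D_tm)^\flat+O(W_\lambda)$. In the Taylor expansion of $\tau_hV^\flat$, the terms with $\nabla^2V^\flat$ are of type (a). By Proposition~\ref{P:taylor} and Lemma~\ref{L:prod}(ii) it follows that, on $\cW_\lambda$,
$$
[L,\Op(\sy)]\equiv\sum_jn_j^\flat\Op(Z_j\sy),\qquad\text{where}\quad \sum_jn_jZ_j\sy=D_t\sy-\sum_{i,l}\xi_l\,\partial_iV_l\,\partial_{\xi_i}\sy .
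$$
The $n_j$ satisfy \eqref{n}, and the $Z_j$ are real vector fields in the variables $(\nabla\eta,a,\xi)$. Since $Z_j(1/\mathsf r)=-\mathsf r^{-2}Z_j\mathsf r$, the system \eqref{para} and Proposition~\ref{P:rem}(d) give
$$
(L+i\Gamma)u\equiv\sum_jn_j^\flat\Op(Z_j\mathsf r/\mathsf r)\,\bar u-\tfrac12(\dv V^\flat)\,\bar u .
$$
Only $\bar u$ appears on the right. By \eqref{n} and Proposition~\ref{P:waves}, $n_j^\flat=\sum_{\mu\les\lambda}\mu^{1/2}p_\mu+O(W_\lambda)$ with $p_\mu\in\cP_\mu$. So the second case of (a) applies.
\end{proof}

\subsection{Straightening the vector field}

Let $r_0>0$ be a small constant, to be fixed in Section~\ref{S:bil} in terms of the range of $(\nabla\eta_0,a_0)$. We take $\epsilon_1\ll r_0$. For a large $\mu_1$, define
$$
k^{(\mu)}=\mathrm{id}\quad(\mu<\mu_1),\qquad k^{(\mu)}=k^{(\mu/2)}-\chi_\mu\cdot\nabla k^{(\epsilon_1\mu)}\quad(\mu\ge\mu_1).
$$
The increment has frequency $\sim\mu$, and its gradient is $O(\beta_\mu\|\nabla k^{(\epsilon_1\mu)}\|_{L^\infty})$. Since $\sum_{\mu\ge\mu_1}\|\beta_\mu\|_{L^\infty}$ is small, the $k^{(\mu)}$ are diffeomorphisms, as close to the identity in $W^{1,\infty}$ as we wish. Their gradients are bounded in $\cS^0$.

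\begin{lemm}\label{L:k}
The fields $b^{(\mu)}=(\partial_t+S_\mu V\cdot\nabla)k^{(\mu)}$ satisfy $|b^{(\mu)}-b^{(\mu/2)}|\les\mu^{-1/2}\beta_\mu^2$.
\end{lemm}
\begin{proof}
This is clear for $\mu<\mu_1$. Assume that it holds below $\mu$, with a constant $C'$. Let $D'=\partial_t+S_\mu V\cdot\nabla$. Then
$$
b^{(\mu)}-b^{(\mu/2)}=V_\mu\cdot\nabla(k^{(\mu/2)}-k^{(\epsilon_1\mu)})+(V_\mu-D'\chi_\mu)\cdot\nabla k^{(\epsilon_1\mu)}-\chi_\mu\cdot D'\nabla k^{(\epsilon_1\mu)} .
$$
The first two terms are $O(\mu^{-1/2}\beta_\mu^2)$. In the third, $D'\nabla k^{(\epsilon_1\mu)}=\nabla b^{(\epsilon_1\mu)}+O(\mu^{1/2}\beta_\mu)$, and
$$|\nabla b^{(\epsilon_1\mu)}|\les C'\sum_{\nu\le\mu}\nu^{1/2}\beta_\nu^2\les C'c_\mu\mu^{1/2}\beta_\mu .$$
As $c_\mu$ is small, the induction closes.
\end{proof}

At frequency $\lambda$ we use the coordinate $z=k(t,x)$, where $k=k^{(\epsilon_1\lambda)}$. Let $\sx$ be the inverse map, and let $\cV f=(\det\nabla\sx)^{1/2}f\circ\sx$. Put
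$$
b=b^{(\epsilon_1\lambda)}\circ\sx,\qquad \tilde\bg=(\nabla k\;\bg^\flat\,{}^t\nabla k)\circ\sx .
$$
Then $\cV L\cV^{-1}=\partial_t+b\cdot\nabla+\frac12\dv b$. We transport the weights by $\sx$ and keep their names. Their properties are preserved, because $k$ is bi-Lipschitz. A tilde marks the operators built from $(b,\tilde\bg)$ instead of $(V,\bg)$.

\begin{lemm}\label{L:z}
In the variable $z$, we have $|\nabla b|\les W_\lambda$ and $|b_\mu|\les\mu^{-1/2}\beta_\mu^2$. The functions $\nabla\sx$, $\bg^\flat\circ\sx$ and $\tilde\bg$ are admissible for $(b,\tilde\bg)$. If $f$ has frequency $\mu\les\lambda$, then
\begin{equation}\label{inter}
\tilde\cD^\pm\Pi(f\circ\sx)=\Pi((\cD^\pm f)\circ\sx)+O(\mu^{1/2}\beta_\mu f^*\circ\sx).
\end{equation}
\end{lemm}
\begin{proof}
By Lemma~\ref{L:prod}(i), composition with $\sx$ preserves $\cS^0$. It also preserves $\cS^1$. Indeed, $\Delta_\mu(n\circ\sx)$ is the integral of $n\det\nabla k\in\cS^1$ against a Lipschitz bump of width $1/\mu$. Now $D_\lambda\bg^\flat$ and $D_\lambda\nabla k$ belong to $\cS^1$, by \eqref{B2} and Lemmas~\ref{L:prod} and~\ref{L:k}. So the three functions are coefficients in the variable $z$.

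The bound on $\nabla b$ follows from Lemma~\ref{L:k}. To bound $b_\mu$, split $b^{(\epsilon_1\lambda)}$ into its increments. Those of frequency $>\mu$ contribute $O(\mu^{-1/2}\beta_\mu^2)$, by \eqref{B2}. If $b'$ is the sum of the others, the mean oscillation of $\nabla(b'\circ\sx)$ is $O(\mu^{-1}|\nabla^2b'|+\beta_\mu|\nabla b'|)=O(\mu^{1/2}\beta_\mu^2)$, which suffices.

At frequency $\mu$, let $H=\nabla\sx^\flat(z)$. Near $z$, the map $\sx$ differs from $z'\mapsto\sx^\flat(z)+H(z'-z)$ by $O(\mu^{-1}\beta_\mu)$ in quadratic mean. Hence, if $f$ has spectrum in $|\xi|\les\mu$,
\begin{equation}\label{cv}
\Op(\sy)(f\circ\sx)(z)=\big[\sy(\bc^\flat(z),{}^tHD/\mu)f\big](\sx^\flat(z))+O(\beta_\mu f^*\circ\sx).
\end{equation}
This proves \eqref{inter} for the dispersive parts. For the transport parts, $\partial_t+b\cdot\nabla$ corresponds exactly to $D_\lambda$. Truncating the two fields at frequency $\epsilon_1\mu$ costs $O(\mu^{1/2}\beta_\mu)$ under $\Pi$.

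Let $m$ be $\bg^\flat$ or $\nabla k$. Then $m_\mu\in\cP_\mu$. For $\nabla k$, this holds because multiplication by $\nabla k^{(\epsilon_1\mu)}$ preserves waves, by the proof of Lemma~\ref{L:k}. Write $\Delta_\mu((m-\tilde\Pi m)\circ\sx)$ as an integral in $x$, and subtract the local mean of $m$. The integral vanishes if $k$ is replaced by its affine approximation. By the Cauchy--Schwarz inequality it is therefore $O(\beta_\mu^2)$. Since $\Delta_\mu((\tilde\Pi m)\circ\sx)\in\cP_\mu$ by \eqref{inter}, $m\circ\sx$ is admissible.
\end{proof}

Our model operator, in the variable $z$, is
$$\cL=\partial_t+b^\flat\cdot\nabla+\tfrac12\dv b^\flat+i\Gamma_0,\qquad \Gamma_0=\tfrac12(\tilde\Gamma+\tilde\Gamma^*).$$
It conserves the $L^2$ norm. A \emph{packet} of frequency $\lambda$ is a function $w(t,z)$ with spectrum in a ball $|\xi-\xi_0|\le r_0\lambda$, where $|\xi_0|\sim\lambda$. We put $\tn w=\|w\|_{X_\lambda}+\|\cL w\|_{Y_\lambda}$.

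\begin{theo}\label{T:red}
For large $\lambda$ there are boundedly many packets $w_j$, and $r\in\cR_\lambda$, such that
$$
\tn{w_j}\les e_\lambda,\qquad |\bu_\lambda|\les\sum_jw_j^*\circ k+|r|,\qquad \|w_j(0)\|_{L^2}\les\sum_{\nu\sim\lambda}\|\bu_\nu(0)\|_{L^2}+c_\lambda e_\lambda .
$$
\end{theo}
\begin{proof}
By \eqref{cv} and \eqref{inter}, $\cV$ preserves the frequency localization up to $O(\beta_\lambda)$, and it carries $\cW_\lambda$ and removable terms to their analogues in $z$. Let $\tilde u=\tilde\Pi\cV u$, so that $\cV u-\tilde u\in\cR_\lambda$.

Change variables in the kernel of $\Gamma$. Up to $O(\lambda^{1/2}\beta_\lambda^2)$, this gives $\cV\Gamma\cV^{-1}=\lambda^{1/2}\int F_h\tau_h\,dh$. Here $F_h$ decays fast in $h$, and is a smooth function of values and averages of $\bc=(\bg^\flat\circ\sx,\nabla\sx)$ on the segment $[z,z+h/\lambda]$. These differ from $\bc^\flat(z)$ by $O(\beta_\lambda)$. Expand $F_h$ at $\bc^\flat(z)$. The constant term gives $\tilde\Gamma$. The linear terms are of type (a), since $\bc$ is admissible. The remainder is cubic.

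Let $\Pi_j$ be cutoffs to balls of radius $r_0\lambda/4$, whose sum is $1$ on a neighborhood of the support of $\Delta_\lambda$. The operators $[\Pi_j,b\cdot\nabla]$, $\dv b$ and $b^\sharp\cdot\nabla$ are $O(W_\lambda)$ here. The terms $[\Pi_j,\tilde\Gamma]\tilde u$ and $(\tilde\Gamma-\Gamma_0)\Pi_j\tilde u$ are of type (d). So Lemma~\ref{L:sym} gives $\cL\Pi_j\tilde u\equiv0$. Let $N_j$ be the function provided by \eqref{rem}. By \eqref{calc1} we may cut it off to the concentric ball of radius $r_0\lambda$. Put $w_j=\Pi_j\tilde u-N_j$. The three bounds follow from Proposition~\ref{P:para} and \eqref{cv}.
\end{proof}

\section{Bilinear estimates}\label{S:bil}

In this section we prove that the weighted part of the norm of a packet is small.

\begin{theo}\label{T:bil}
Every packet of frequency $\lambda$ satisfies $\|W_\lambda^{1/2}w\|\le o(1)\tn w$.
\end{theo}

\subsection{A bounded virial weight}

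Let $F$ be smooth and odd, with $F'>0$ on $(-\frac12,\frac12)$ and $F'=0$ elsewhere. For a unit vector $\theta_0$, put
$$\Theta_0(z)=F(\theta_0\cdot z/\jp z)\,(2-\jp z^{-\delta}),\qquad \vartheta=\theta_0\cdot\nabla\Theta_0 .$$
Then $|\nabla^j\Theta_0|\les\jp z^{-j}$, and
\begin{equation}\label{vir}
\vartheta\gtrsim|\nabla\Theta_0|+\jp z^{-1-\delta}\gtrsim|\nabla\vartheta|,\qquad \vartheta(z+h)\les\jp h^3\vartheta(z).
\end{equation}
Indeed, both terms of $\vartheta$ given by the product rule are nonnegative. The first dominates the gradient of the first factor, and is $\gtrsim\jp z^{-1}$ where $|\theta_0\cdot z|\le\jp z/4$. Elsewhere the second is $\gtrsim\jp z^{-1-\delta}$. The last inequality follows from the mean value theorem.

The functions $\nabla\eta_0$ and $a_0$ are uniformly continuous. So there is a partition of unity $(\chi_i)$, with bounded derivatives and overlap, such that $\tilde\bg$ stays within $O(r_0)$ of a constant matrix $\bg_i$ near the support of $\chi_i$. In the identities below, the derivatives of the $\chi_i$ give bounded contributions, which we do not mention again.

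We shall also use the following consequence of Lemma~\ref{L:z}. If $b'$ is $b$ truncated at a frequency $\les\mu$, then
\begin{equation}\label{bdiff}
|b'(z)-b'(z')|\les|z-z'|\sum_{\kappa\le\mu}\kappa^{1/2}\big(\beta_\kappa^2(z)+\beta_\kappa^2(z')\big).
\end{equation}

\subsection{Waves with separated frequencies}

\begin{prop}\label{P:trans}
Let $w,w'$ be packets of large frequencies $\mu\ll\nu$, with $\tn w,\tn{w'}\le1$. Considering both as functions of $x$, we have
$$\iint|w|^2\,(\omega_\mu*|w'|^2)\,dx\,dt\les\mu^{d-1/2}.$$
\end{prop}
\begin{proof}
We work in the coordinate attached to $w$. Let $\varrho(z')dz'$ be the image there of the mass density of $w'$. Put $\ell=r_0\mu$. Let $\Theta_i,\vartheta_i$ be the functions above for the direction of $\partial_\xi\gamma(\bg_i,\xi_0)$, and set
$$\Theta=\sum\chi_i(z)\Theta_i(\ell(z-z')),\qquad \vartheta=\sum\chi_i(z)\vartheta_i(\ell(z-z')).$$
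The integral $\iint\Theta|w(z)|^2\varrho(z')$ is bounded. We differentiate it in time. The sources $\cL w$ and $\cL w'$ contribute $O(1)$ after integration, by the duality between $X$ and $Y$.

The dispersion of $w$ contributes $\langle i[\Gamma_0,\Theta]w,w\rangle$. By Taylor's formula in the kernel,
$$i[\Gamma_0,\Theta]=\nabla_z\Theta\cdot\Op(\partial_\xi\gamma)+O\big((r_0+\beta_\mu)\mu^{-1/2}\ell\vartheta\big).$$
On the spectrum of $w$, the symbol $\partial_\xi\gamma-\partial_\xi\gamma(\bg_i,\xi_0)$ is $O(r_0\mu^{-1/2})$, with a kernel of width $1/\ell$. By \eqref{vir} the weight $\vartheta$ can be moved across this kernel. So, if $r_0$ is small, the contribution is $\gtrsim\mu^{-1/2}\ell\iint\vartheta|w|^2\varrho$.

The dispersion of $w'$ contributes at most $C\nu^{-1/2}\ell\iint\vartheta|w|^2\varrho$, which is absorbed. The transport velocities of the two packets correspond, in the variable $x$, to $S_{\epsilon_1\mu}V$ and $S_{\epsilon_1\nu}V$, up to $o(\mu^{-1/2})$. At a given point they differ by $o(\mu^{-1/2})$, which is absorbed too. There remains $(b^\flat(z)-b^\flat(z'))\cdot\nabla\Theta$. By \eqref{bdiff} it is $O(W_\mu(z)+W_\nu(z'))$, and contributes $O(1)$. Since $\omega_\mu(z-z')\les\mu^d\vartheta$, the proposition follows.
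\end{proof}

By \eqref{A1} and \eqref{A2}, Theorem~\ref{T:red} applies to the solution itself, with $e_\nu=\nu^{-1-d/2-\sigma}c_\nu$. Let $w$ be a packet of frequency $\lambda$ with $\tn w\le1$. Put
$$J_\nu=\iint|w|^2\,(\omega_\kappa*|\bmm_\nu|^2)\,dx\,dt,\qquad \kappa=\min(\nu,\lambda).$$
We claim that, unless $\nu\sim\lambda$,
\begin{equation}\label{J}
J_\nu\les\min(1,T\kappa^{1/2})\,\kappa^{d-1/2}\nu^{-d-2\sigma}c_\nu^2 .
\end{equation}
The bound containing $T$ follows from $\omega_\kappa\le\kappa^d$, and it settles the case of bounded $\nu$. For the other bound, apply Proposition~\ref{P:trans} to the packets which make up $\bmm_\nu=\nu\bu_\nu$. The remainder $r$ contributes at most $\kappa^d\nu^2\|r\|^2\les\kappa^d\nu^{3/2}e_\nu^2$.

For $\nu\sim\lambda$ we have at least $J_\nu\les\lambda^{-1/2}$, since $\|W_\lambda^{1/2}w\|\le1$. Inserting these bounds in the definition of $\beta_\mu$, we get
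\begin{equation}\label{beta}
\mu^{1/2}\|\beta_\mu w\|^2\les\mu^{-2\sigma}c_\mu^2+(\mu/\lambda)^{1/2-2\delta}\qquad(\mu\le\lambda).
\end{equation}

\subsection{Waves with nearby frequencies}

\begin{prop}\label{P:L4}
If $w$ is a packet of frequency $\lambda$ with $\tn w\le1$, then $\|w\|_{L^4_{t,z}}^4\les\lambda^{d-1/2+2\sigma}$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to pairs.} Define $\ell_0$ by $\ell_0^d=\lambda^{d-1/2+2\sigma}$, and let $\Psi(t,z,z')=w(t,z)w(t,z')$. A \emph{relative cutoff} is a multiplier $Q=\chi((D_z-D_{z'}-\zeta_0)/\ell)$ with $\chi\in C_c^\infty$. It is a superposition of the shifts $(z,z')\mapsto(z+h/\ell,z'-h/\ell)$. Let $K_0$ be a large constant. We claim that
\begin{equation}\label{L4}
\|w\|_{L^4}^4\les\ell_0^d+\sum_{\ell_0\le\ell\ll\lambda}I_\ell,\qquad I_\ell=\max_Q\iiint\omega_\ell(z-z')|Q\Psi|^2,
\end{equation}
where $Q$ ranges over boundedly many relative cutoffs with $|\zeta_0|\sim K_0\ell$.

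Write $\int|w|^4$ as an integral over $\xi_1+\xi_2=\xi_3+\xi_4$. Decompose it dyadically according to $|(\xi_1-\xi_3,\xi_1-\xi_4)|\sim K_0\ell$, and split $w=\sum w_\alpha$ into cubes of side $\ell$. Only quadruples of cubes at mutual distances $\les K_0\ell$ contribute. Since $\xi_1-\xi_3=\xi_4-\xi_2$ and $\xi_1-\xi_4=\xi_3-\xi_2$, each quadruple splits into two pairs $(\alpha,\alpha')$ at a distance $\sim K_0\ell$. The dyadic multiplier is a superposition of shifts of length $1/\ell$. So the piece is bounded by $\sum\iint\omega_\ell(z-z')|w_\alpha(z)w_{\alpha'}(z')|^2$, the sum being over such pairs. For a given offset $\zeta_0$ of the two cubes, Bessel's inequality bounds $\sum|w_\alpha\otimes w_{\alpha'}|^2$ by $(\omega_\ell\otimes\omega_\ell)*|Q\Psi|^2$. The part $\ell\le\ell_0$ is $O(\ell_0^d)$ by Bernstein's inequality. This proves \eqref{L4}.

\emph{Step 2: commutation.} Fix $\ell$ and put $\rho=\ell/\lambda$. Let $R\in[1/\ell,\infty]$ and $\theta\in(0,1]$ be parameters, and set
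$$
\sB=\sum_{\ell\le\mu\le\lambda}\beta_\mu,\qquad
\sW=W_\lambda+\omega_\ell*W_\lambda+\frac{\ell^{1/2}\sB^2}{\theta\rho},\qquad
\sF=\frac1\rho\sum_{\mu\le\ell}\min(1,\mu R)\,\mu^{1/2}\beta_\mu^2 .
$$
For functions of $(z,z')$, each weight means the sum of its values at $z$ and at $z'$. The averages of $\sB^2,\sW,\sF$ at the scales $1/\ell$ and $1/\lambda$ are bounded by the same weights. By Schur's test and duality, relative cutoffs and the operators $\Op(\sy)$ are therefore bounded on all the weighted spaces below. In this proof we say that an operator is
\begin{itemize}
\item $O(\sB)$ if it maps $L^2(\sB^2)$ to $L^2$, and $L^2$ to $L^2(\sB^{-2})$;
\item $O(\sW)$ if it maps $L^2(\sW)$ to $L^2(\sW^{-1})$;
\item $O(\sF)$ if it maps $L^2(\sF)$ to $L^2(\sF^{-1}\jp{(z-z')/R}^{-2})$.
\end{itemize}
Note that $\theta^{-1}\rho^{-1/2}\lambda^{1/2}O(\sB)O(\sB)$ is $O(\sW)$.

Let $\bL=\cL_z+\cL_{z'}-\partial_t$, and let $\mathbf\Gamma$ be the sum of the two operators $\Gamma_0$. Define $\bL_\ell$ and $\mathbf\Gamma_\ell$ by truncating the coefficients at $\epsilon_1\ell$ instead of $\epsilon_1\lambda$. Then $\bL\Psi$ is bounded in $L^2_tL^2(W_\lambda^{-1})$, and $\bL-\bL_\ell=\lambda^{1/2}O(\sB)+O(\sW)$ by Lemma~\ref{L:z}. For any relative cutoff we have
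\begin{equation}\label{comm}
\bL_\ell Q-Q\bL=E+O(\sW)+O(\sF)\tilde Q,\qquad
E=i[\mathbf\Gamma_\ell,Q]-iQ(\mathbf\Gamma-\mathbf\Gamma_\ell)=\lambda^{1/2}O(\sB),
\end{equation}
where $\tilde Q$ is a wider relative cutoff.

To check this, only the transport by $b_\mu$, $\mu\le\epsilon_1\ell$, needs comment. Write $\nabla_{z'}=\nabla_z+(\nabla_{z'}-\nabla_z)$. The second part is $O(\ell)$ on the range of $\tilde Q$, so its commutator is $O(\sW)$. In the commutator of the first part, $\nabla_z=O(\lambda)$ is multiplied by
$$
b_\mu(z+h/\ell)-b_\mu(z)+b_\mu(z'-h/\ell)-b_\mu(z').
$$
This is a second difference. Up to powers of $\jp h$, it is bounded by
$$\ell^{-1}\mu^{1/2}\beta_\mu^2\min\big(1,\mu|z-z'|+\mu/\ell\big)\les\ell^{-1}\mu^{1/2}\beta_\mu^2\min(1,\mu R)\jp{(z-z')/R}.$$
This gives the term $O(\sF)\tilde Q$.

\emph{Step 3: a truncated normal form.} The coefficients of $\Gamma_0$ are admissible. Hence $E\Psi$ is a superposition of sums
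$$\sum_{\mu\le\lambda}\lambda^{1/2}\min(1,\mu/\ell)\,Q'(p_\mu Q''\Psi).$$
Here $p_\mu\in\cP_\mu$ depends on one of the two variables, say $z$, and $Q'$ is a relative cutoff. The operator $Q''$ is a shift of length $\sim1/\lambda$, composed for $\mu\le\epsilon_1\ell$ with a relative cutoff. In that range the factor $\mu/\ell$ comes from the commutator.

Lemma~\ref{L:NF} would remove these terms by a correction of size $\rho^{-1/2}\sB$, which need not be bounded. So we put $\tau=\theta\rho^{1/2}$ and replace each wave $p$ in $p_\mu$ by
$$\tilde p=\tilde\Pi\big(p\,(1+|p|^2/\tau^2)^{-1/2}\big).$$
The nonlinear function here differs from $p$ by $O(|p|^2/\tau)$, and its differential differs from the identity by $O(|p|/\tau)$. Since $|D_\mu p|\les\mu^{1/2}\beta_\mu$, we get
$$|\tilde p|\les\min(\beta_\mu,\tau),\qquad |\tilde p-p|+\mu^{-1/2}|\tilde\cD^\pm\tilde p|\les\beta_\mu^2/\tau .$$
Now apply Lemma~\ref{L:NF} in the variable $z$. Its operator $N(\tilde p,\cdot)$ commutes with $\cL_{z'}-\partial_t$. Let $\Psi_1$ be the corresponding superposition of the sums
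$$\sum_\mu\lambda^{1/2}\mu^{-1/2}\min(1,\mu/\ell)\,Q'N(\tilde p,Q''\Psi).$$
The numerical factors add up to $O(\rho^{-1/2})$. So the map $\Psi\mapsto\Psi_1$ is $\rho^{-1/2}O(\sB)$. It also has norm $O(\theta)$ on $L^2$ and on all our weighted spaces.

We list the terms of $\bL_\ell\Psi_1-E\Psi$.
\begin{itemize}
\item The remainder in $p_\mu$, the difference $\tilde p-p$ and the defect $\tilde\cD^\pm\tilde p$ give a factor $\lambda^{1/2}\tau^{-1}\sum_\mu\min(1,\mu/\ell)\beta_\mu^2$. They are $O(\sW)\Psi$.
\item The error in Lemma~\ref{L:NF} is $\rho^{-1/2}\lambda^{1/2}O(\sB)O(\sB)\Psi=O(\sW)\Psi$.
\item We move $\bL$ past $Q'$ and $Q''$ by \eqref{comm}. To the terms $\lambda^{1/2}O(\sB)$ we apply the bound $\rho^{-1/2}O(\sB)$, and to the others the bound $O(\theta)$. This gives $O(\sW)\Psi+\theta\,O(\sF)\Psi$.
\item The terms containing $\bL\Psi$ are bounded in $L^2_tL^2(\sW^{-1})$.
\end{itemize}
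Put $\tilde\Psi=Q\Psi-\Psi_1$. It is bounded in $L^\infty L^2$, and its relative frequency is $\zeta_0+O(\ell)$. By the Cauchy--Schwarz inequality, for every bounded $\Theta$ supported in $|z-z'|\le2R$,
\begin{equation}\label{M}
\int_0^T|\langle\bL_\ell\tilde\Psi,\Theta\tilde\Psi\rangle|\,dt\les M_\ell:=1+\|\sW^{1/2}w\|^2+\|\sF^{1/2}\tilde Q\Psi\|^2+\theta^2\|\sF^{1/2}w\|^2 .
\end{equation}

\emph{Step 4: the virial identity.} The Hessian of $|\xi|^{1/2}$ is invertible, hence so is that of $\gamma$. Thus $\partial^2_\xi\gamma(\bg_i,\xi_0)\zeta_0$ has length $\sim K_0\ell\lambda^{-3/2}$. Let $\Theta_i,\vartheta_i$ correspond to its direction. Define $\Theta$ and $\vartheta$ as in the proof of Proposition~\ref{P:trans}, and multiply $\Theta$ by a bump function of $(z-z')/R$. We differentiate the bounded quantity $\langle\Theta\tilde\Psi,\tilde\Psi\rangle$. The source contributes $O(M_\ell)$ by \eqref{M}, and so does the transport by \eqref{bdiff}.

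It remains to study $i[\mathbf\Gamma_\ell,\Theta]$. By Taylor's formula in the kernel, it equals $\nabla_z\Theta$ times the difference of the two group velocities, up to $O(\lambda^{-3/2}(\ell^2\vartheta+\ell/R))$. In both group velocities we freeze the coefficient at $\bg'=S_{\epsilon_1\ell}\tilde\bg(z)$. By \eqref{B1}, this changes it by $O(\jp{\ell(z-z')}^{1/2}\beta_\ell)$. The resulting error is
$$
\lambda^{-1/2}|\nabla\Theta|\jp{\ell(z-z')}^{1/2}\beta_\ell\les\ell\lambda^{-3/2}|\nabla\Theta|+\lambda^{1/2}\beta_\ell^2\les\lambda^{-3/2}(\ell^2\vartheta+\ell/R)+\sW .
$$
On the spectrum of $\tilde\Psi$, and near the support of $\chi_i$,
$$
\partial_\xi\gamma(\bg',\xi)-\partial_\xi\gamma(\bg',\xi')=\big(\partial_\xi^2\gamma(\bg_i,\xi_0)+O(r_0\lambda^{-3/2})\big)\big(\zeta_0+O(\ell)\big).
$$
Both errors are multipliers with kernels of width $\les1/\ell$, across which $\vartheta$ can be moved. So, if $r_0$ is small and $K_0$ is large, the main term $K_0\ell^2\lambda^{-3/2}\vartheta$ absorbs all the errors containing $\vartheta$. Where $|z-z'|\ge R$ we simply use $\vartheta\les(\ell R)^{-1}$. Therefore
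$$\ell^2\lambda^{-3/2}\iiint\vartheta|\tilde\Psi|^2\les M_\ell+\ell\lambda^{-3/2}/R .$$
Moreover $\ell^2\lambda^{-3/2}\|\Psi_1\|^2\les\rho\lambda^{1/2}\|\sB w\|^2\les M_\ell$. Since $\omega_\ell\les\ell^d\vartheta$, we obtain
\begin{equation}\label{I}
I_\ell\les\ell^{d-2}\lambda^{3/2}M_\ell+\ell^{d-1}/R .
\end{equation}

\emph{Step 5: summation.} By \eqref{beta}, $\ell^{1/2}\|\sB w\|^2\les\ell^{-2\sigma}c_\ell^2+\rho^{1/2-2\delta}$. Also $\omega_\ell*W_\lambda\les\rho^{-\delta}W_\lambda$.

Let $d\ge3$. Take $R=\infty$ and $\theta=\min(1,c_\ell+\rho^{1/5})$. Then $I_\ell\les\lambda^{d-1/2}\rho M_\ell$, and
$$\rho M_\ell\les c_\ell+\rho^{1/5}+\sum_{\mu\le\ell}\mu^{1/2}\|\beta_\mu\tilde Q\Psi\|^2 .$$
The first two terms are summable in $\ell$, because $c\in\ell^1$. The cutoffs $\tilde Q$ for different $\ell$ have boundedly overlapping supports. Since $|\nabla\beta_\mu|\les\mu\beta_\mu$, we also have $\|[\beta_\mu,\tilde Q]\Psi\|\les(\mu/\ell)\|\beta_\mu\Psi\|$. So the last terms add up to at most $C\sum_{\mu\le\lambda}\mu^{1/2}\|\beta_\mu w\|^2\les1$, as required.

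Let $d\le2$. Take $\theta=1$ and $R=\ell_0^{-1}(\ell/\ell_0)^d$. By \eqref{beta}, $M_\ell\les\rho^{-1}(R^{2\sigma}+\rho^{1/2-2\delta})$. Thus \eqref{I} gives
$$I_\ell\les\lambda^{5/2}\ell^{d-3}R^{2\sigma}+\lambda^{2+2\delta}\ell^{d-5/2-2\delta}+\ell_0^{d+1}/\ell .$$
Each term is a negative power of $\ell$. So the sum is $O(\ell_0^d)$ provided that
$$\lambda^{5/2}\le\ell_0^{3+2\sigma},\qquad \lambda^{2+2\delta}\le\ell_0^{5/2+2\delta}.$$
If $d=2$, then $\ell_0=\lambda^{3/4+\sigma}$. The first condition is an equality, and the second holds for small $\delta$ because $\sigma>1/20$. If $d=1$, then $\ell_0=\lambda^{1/2+2\sigma}$, and both hold for small $\delta$ because $\sigma>3/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bil}]
Let $\tn w\le1$. By H\"older's inequality and Proposition~\ref{P:L4}, applied to $w$ and to the packets in $\bmm_\nu$, the bound \eqref{J} also holds for $\nu\sim\lambda$. Expanding the definition of $W_\lambda$, we get
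$$
\|W_\lambda^{1/2}w\|^2\les T+\sum_{\nu\le\lambda}\nu^{1/2}J_\nu+\sum_{\nu>\lambda}\nu^{1/2}(\nu/\lambda)^{1/4}J_\nu
\les T+\sum_\nu\min(1,T\nu^{1/2})c_\nu^2+c_\lambda^2 ,
$$
which is $o(1)$.
\end{proof}

\section{Cauchy problem}\label{S:cauchy}

Let $(s,q)$ be the indices of $\cF$. We take $N_0\ge s+d+10$.

\subsection{Smooth approximations of the data}

The space $\cF$ is not linear, so we need coordinates on it. For a large $\mu_2$, let $T_f\eta=\sum_{\nu\ge\mu_2}(S_{\nu/8}f)\eta_\nu$ and $\Upsilon=\psi-T_B\eta$. For $\eta$ near $\eta_0$, the map $f\mapsto T_f\eta$ has a small norm from $L^2$ to $H^1$, and from $H^{-1/2}$ to $H^{1/2}$. By \eqref{rellich}, $\psi\mapsto\Upsilon$ is therefore an isomorphism of $H^1$. If $\eta,\Upsilon\in H^\infty$, then $\psi=\Upsilon+T_B\eta\in H^\infty$.

By \eqref{BV}, $\nabla\Upsilon=V+(B-T_B)\nabla\eta-T_{\nabla B}\eta$. The usual paraproduct estimates then show that $U\mapsto(\eta,\Upsilon)$ is continuous from $\cF$ to $B^{s+1/2}_{2,q}\times B^{s+1}_{2,q}$.

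\begin{lemm}\label{L:dense}
Let $U\in\cF$ be close to $U_0$ in $\cE$. Let $U^n$ be smooth states whose coordinates converge to those of $U$ in $B^{s+1/2}_{2,q}\times B^{s+1}_{2,q}$. Then $U^n\to U$ in $\cF$. Moreover, $U\mapsto a$ is continuous from $\cE$ to the space of bounded uniformly continuous functions.
\end{lemm}
\begin{proof}
The Taylor sign condition plays no role here. By (F1) and \eqref{rellich}, $(G(\eta^n)-G(\eta))\psi$ is bounded in $L^2$ and tends to $0$ in $H^{-1/2}$. For any sequence $f^n$ which is bounded in $L^2$ and tends to $0$ in $H^{-1}$, dominated convergence gives $T_{f^n}\eta\to0$ in $H^1$. It follows that $\psi^n\to\psi$ in $H^1$ and $v^n\to v$ in $H^{-1}$. We must show that the high frequencies of $v^n$ are uniformly small.

Let $c$ be $\nu^{-\delta}$ plus the envelope of $\nu^{s_*}(\nu^{1/2}\|\eta^n_\nu\|_{L^2}+\nu\|\Upsilon^n_\nu\|_{L^2})$. These sequences converge in $\ell^{q_*}$, so the constants below are uniform for large $n$. Let $\alpha\le1$ be the largest number such that $\alpha\nu^{s_*}\|v^n_\nu\|_{L^2}\le c_\nu$ for all $\nu$. The state $(\eta^n,\alpha\psi^n)$ satisfies \eqref{A1} with $2c$, so \eqref{fixed} applies to it. There we may replace $\tilde\varphi$ by $\Upsilon$, since $\tilde\Pi(\tilde\varphi-\Upsilon)=O(\lambda^{-1/2}\beta_\lambda)\sum_{\nu\sim\lambda}\eta_\nu^*$. Using \eqref{rellich} for the low frequencies, we get
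$$\alpha\nu^{s_*}\|v^n_\nu\|_{L^2}\le(C\alpha+\tfrac12)c_\nu .$$
Hence $\alpha\gtrsim1$, and $U^n$ satisfies \eqref{A1} with a fixed multiple of $c$. Now apply \eqref{fixed} to $U^n$ at the level $s$, and absorb the last term. This bounds $\nu^s\|v^n_\nu\|_{L^2}$ by a constant times the analogue of $c$ at that level. So $v^n\to v$ in $B^s_{2,q}$, and $\psi^n\to\psi$ in $B^{s+1/2}_{2,q}$ by \eqref{BV}.

By \eqref{taylor} and (F1), $U\mapsto\fa-g$ is continuous into $H^{-1/2}$. For smooth states, Step 2 of the proof of Proposition~\ref{P:taylor} gives $\|\fa_\mu\|_{L^\infty}\les\mu^{-\sigma}c_\mu$, locally uniformly. By density this holds for all states. The series converges, with locally uniformly small tails, and this proves the last claim.
\end{proof}

\subsection{A priori estimates}

\begin{prop}\label{P:ap}
Let Assumption~\ref{A} hold with $\varepsilon$ and $T$ small. Let $e^0$ be a sequence as in (N) or (L), such that $\|\bu_\nu(0)\|_{L^2}\le e^0_\nu$. Then for all $\nu$,
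$$\|\bu_\nu\|_{L^\infty L^2}\le Ce^0_\nu,\qquad \|W_\nu^{1/2}\bu_\nu\|\le\varepsilon'e^0_\nu,$$
where $\varepsilon'\to0$ as $\varepsilon,T\to0$.
\end{prop}
\begin{proof}
Let $C'\ge1$ be the least constant such that $\|\bu_\nu\|_{X_\nu}\le C'e^0_\nu$ for all $\nu$. It is finite by smoothness. Apply Theorem~\ref{T:red} with $e=C'e^0$. By Theorem~\ref{T:bil}, $\|W_\lambda^{1/2}w_j\|=o(1)e_\lambda$. So the energy identity for $\cL$ gives
$$\|w_j\|_{L^\infty L^2}^2\le\|w_j(0)\|_{L^2}^2+2\|\cL w_j\|_{Y_\lambda}\|W_\lambda^{1/2}w_j\|\les(e^0_\lambda)^2+o(1)e_\lambda^2 .$$
Thus $\|\bu_\lambda\|_{X_\lambda}\le(C+o(1)C')e^0_\lambda$ and $\|W_\lambda^{1/2}\bu_\lambda\|=o(1)e_\lambda$ for large $\lambda$.

Below any fixed frequency, $\|W_\lambda^{1/2}\bu_\lambda\|\les T^{1/2}e_\lambda$. There $\|\bu_\lambda\|_{L^\infty L^2}\les e^0_\lambda$ in case (N), by \eqref{A1}. In case (L), \eqref{lin} and (F1) give $\|\partial_t\bu_\lambda\|_{L^2}\les\|e\|_{\ell^2}\les e_\lambda$. Altogether $C'\le C+C'/2$, and both bounds follow.
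\end{proof}

We now close the assumption. Let $c^0$ be $\nu^{-\delta}$ plus the envelope of $\nu^{d/2+\sigma}\|\bmm_\nu(U_0)\|_{L^2}$. For a smooth solution on $[0,T]$, let $c-c^0$ be the envelope of
$$\nu^{d/2+\sigma}\sup_{t\le T}\|\bmm_\nu(U(t))-\bmm_\nu(U_0)\|_{L^2}.$$
Then \eqref{A1} holds. If the datum is close enough to $U_0$, the other conditions of Assumption~\ref{A} hold strictly for $T=0$, and they involve quantities which are continuous in $T$.

As long as they hold, Proposition~\ref{P:ap} improves \eqref{A2} by a factor $1/2$. It also bounds $\nu^{d/2+\sigma}\|\bmm_\nu\|_{L^\infty L^2}$ by $C$ times the value of $c_\nu$ at $T=0$. Moreover, $\partial_t(\eta,\psi,v)$ is bounded in $L^2$. Hence $\|c-c^0\|_{\ell^{q_*}}$ and the distance in $\cE$ from $U(t)$ to $U_0$ tend to $0$ as $T\to0$ and $U(0)\to U_0$. By Lemma~\ref{L:dense}, so does $\|a-a_0\|_{L^\infty}$. All the conditions are thus improved.

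Proposition~\ref{P:ap} also bounds the solution in $\mathcal H^{N_0-1}_2$. By (F2), we obtain a time $T>0$ and a neighborhood of $U_0$ such that every smooth datum in it has a smooth solution on $[0,T]$ which satisfies Assumption~\ref{A}.

\subsection{Contraction estimates}

Let $U^0,U^1$ be smooth data in a smaller neighborhood $\mathcal U$. Join them by the path $U^\alpha$, $0\le\alpha\le1$, which is straight in the coordinates $(\eta,\Upsilon)$. By Lemma~\ref{L:dense} it stays in the previous neighborhood. Let a dot denote $\partial_\alpha$.

Multiplication by a function in $\R+B^{s_*-1/2}_{2,q_*}$ is bounded on $H^{\pm1/2}$. So (F1) and (F3) give $\|\dot B\|_{H^{-1/2}}\les\|(\dot\eta,\dot\psi)\|_{H^{1/2}}$. From $\dot\psi=\dot\Upsilon+T_B\dot\eta+T_{\dot B}\eta$ we then get, if $\mu_2$ is large,
$$\|\dot\psi-\dot\Upsilon\|_{H^{1/2}}\le\tfrac12\|\dot\Upsilon\|_{H^{1/2}}+C\|\dot\eta\|_{H^{1/2}} .$$
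Since $\dot\eta$ and $\dot\Upsilon$ are constant, integration in $\alpha$ bounds $\dot\Upsilon$ by $C\|U^1-U^0\|_{H^{1/2}}$. The same bound follows for $\dot\psi$ and $\dot\psi-B\dot\eta$ in $H^{1/2}$.

By (F2), the solutions issued from $U^\alpha$ are Lipschitz in $\alpha$, with values in a Sobolev space of high order. So they are differentiable almost everywhere, and the derivative solves \eqref{lin}. Apply Proposition~\ref{P:ap} in case (L). For $e^0$ take the envelope of the data plus $\nu^{-\delta}$ times their norm in $L^2\times H^{1/2}$. Integrating in $\alpha$, we obtain assertion 4 of Theorem~\ref{main} for smooth solutions.

\subsection{Existence and uniqueness}

Let a datum in $\mathcal U\cap\cF$ be given. Truncating its coordinates in frequency, we approximate it in $\cF$ by smooth data, by Lemma~\ref{L:dense}. By assertion 4, their solutions form a Cauchy sequence in $C^0([0,T];L^2)$. The envelopes of the data converge in $\ell^q$. So, by Proposition~\ref{P:ap}, the high frequencies of $(\eta,v)$ are uniformly small in $B^{s+1/2}_{2,q}\times B^s_{2,q}$. The low frequencies of $v$ converge by (F1), and $\psi$ converges by \eqref{BV}. The sequence therefore converges in $C^0([0,T];\cF)$.

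The right side of \eqref{WW} is continuous from $\cE$ to $H^{1/2}\times H^{1/2}$, so the limit is a solution. Assertions 2 and 4 and the envelope bounds pass to the limit. The same argument, applied to any convergent sequence of data, gives assertion 3. Let $\mathsf S_t$ be the flow so constructed. By density it has the semigroup property.

For uniqueness we use an argument which is familiar for Lipschitz semigroups of conservation laws \cite{Br}. Let $U\in C^0([0,T];\cE)$ be any solution with $U(0)\in\mathcal U$. Let $t_1$ be so small that $U$ stays in $\mathcal U$ on $[0,t_1]$. Both $h\mapsto U(t+h)$ and $h\mapsto\mathsf S_hU(t)$ are $C^1$ with values in $H^{1/2}$. At $h=0$ they have the same value, and hence the same derivative. By assertion 4, the continuous function $f(t)=\mathsf S_{t_1-t}U(t)$ satisfies
$$\|f(t+h)-f(t)\|_{L^2}\le C\|U(t+h)-\mathsf S_hU(t)\|_{H^{1/2}}=o(h)\qquad(h\to0^+).$$
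So $f$ is constant, and $U(t_1)=\mathsf S_{t_1}U(0)$. Every state $\mathsf S_tU(0)$ satisfies the hypotheses made on $U_0$, so the argument can be restarted from it. Thus $U(t)=\mathsf S_tU(0)$ on $[0,T]$. This completes the proof of Theorem~\ref{main}.\qed

\appendix
\section{Normal forms}\label{S:app}

\begin{proof}[Proof of Lemma~\ref{L:NF}]
Consider $\Omega=\iota_0\gamma(\xi+\xi')-\iota_1\gamma(\xi)-\iota_2\gamma(\xi')$, for $|\xi|\sim\mu$ and $|\xi'|\sim|\xi+\xi'|\sim\lambda$. The function $\gamma^2$ is a norm, and
$$\sqrt\alpha+\sqrt{\alpha'}-\sqrt{\alpha+\alpha'}\ge\tfrac12\min(\alpha,\alpha')^{1/2}\qquad(\alpha,\alpha'>0).$$
So $|\Omega|\gtrsim\mu^{1/2}$ for all signs. If $\iota_0\ne\iota_2$ and $\mu\ll\lambda$, then $|\Omega|\sim\lambda^{1/2}$. If $\iota_0=\iota_2$ and $\mu\ll\lambda$, then $\gamma(\xi+\xi')-\gamma(\xi')$ is $\mu\lambda^{-1/2}$ times a smooth function of $(\bg,\xi/\mu,\xi'/\lambda)$. In all cases $\Omega_0\Pi(\xi+\xi')/(i\Omega)$ is a smooth function of these variables, with uniform bounds. Cut it off in $\xi$ and $\xi'$, let $m_{h,h'}(\bg)$ be its Fourier transform, and put
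$$N(f,w)=\iint m_{h,h'}(\bg)^\flat\,f(\cdot+h/\mu)\,w(\cdot+h'/\lambda)\,dh\,dh',$$
where $\flat$ refers to the frequency $\lambda$.

Apply $D_\lambda$ by the Leibniz rule. On the coefficient it gives $O(\lambda^{1/2}\beta_\lambda)$. Commuting it with the shifts, and replacing $D_\lambda f$ by $D_\mu f$, costs a factor
$$\lambda^{1/2}\beta_\lambda+\mu\sum_{\mu\le\kappa\le\lambda}\kappa^{-1/2}\beta_\kappa\les\lambda^{1/2}\beta_\lambda .$$
For the dispersive terms at a point $x$, freeze all coefficients at $\bg^\flat(x)$. This costs $\lambda^{1/2}\beta_\lambda+\mu^{1/2}\sum_{\mu\le\kappa\le\lambda}\beta_\kappa\les\lambda^{1/2}\beta_\lambda$. With frozen coefficients the identity is exact.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:rem}]
The first condition in \eqref{rem} follows from \eqref{P1} and \eqref{P2}. The same inequalities bound in $Y_\lambda$ every term which contains a remainder of $p$ or of $w$. So we may assume that $p$ and $w$ have definite signs.

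(a) In both cases, Lemma~\ref{L:NF} leads to $N=\sum_\mu O((\mu/\lambda)^{1/2})N(p_\mu,w_\lambda)$. Since $\sum(\mu/\lambda)^{1/2}\beta_\mu\les\beta_\lambda$, we have $|N|\les\beta_\lambda w_\lambda^*$, and so $N\in\cR_\lambda$. The error is bounded by
\begin{equation}\label{err}
\beta_\lambda\big(\lambda^{1/2}\beta_\lambda w^*+(\cD^\pm w)^*\big)
\end{equation}
with $w=w_\lambda$, and this is cubic.

(c) Use $N(w_\mu,p_\lambda)$. It is bounded by $\beta_\lambda w_\mu^*$, and the error is \eqref{err} with $w=w_\mu$. The gain $(\mu/\lambda)^{1/8}$ comes from \eqref{P1} and from $\|\cD^\pm w_\mu\|\les\mu^{1/4}e_\mu$.

(b) We argue by duality, putting a test function $f$ in the low frequency slot. Apply Lemma~\ref{L:NF} to $\Pi f$ and $w_\nu$, with the frequencies $(\lambda,\nu)$ and with $\iota_0$ opposite to the sign of $p_{\nu'}$. Take $\iota_1=-$, and normalize $N$ so that $\Omega_0=\lambda^{1/2}$. Define $N'$ by $\int N'f=\int p_{\nu'}N(\Pi f,w_\nu)$. At frequency $\kappa$, the transpose of $\cD^\pm$ is $-\cD^\mp+O(\kappa^{1/2}\beta_\kappa)$. So integration of the identity against $p_{\nu'}$ gives
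$$
|N'|\les\omega_\lambda*(\beta_\nu w_\nu^*),\qquad
|\lambda^{1/2}\Pi(p_{\nu'}w_\nu)-\cD^+N'|\les\omega_\lambda*\big(\beta_\nu(\nu^{1/2}\beta_\nu w_\nu^*+(\cD^\pm w_\nu)^*)\big),
$$
after replacing $\Pi$ by its transpose. We conclude by \eqref{P1} and \eqref{P2}.

(d) By Lemma~\ref{L:prod}, up to $O(\beta_\lambda^2)$ these differences of operators are superpositions of $m_1^\flat(\tau_hm_2^\flat-m_2^\flat)\tau_{h'}$, with admissible $m_1,m_2$. Since $\tau_hm_2^\flat-m_2^\flat=\sum_{\mu\les\lambda}(\mu/\lambda)p_\mu$ with $p_\mu\in\cP_\mu$, case (a) applies.
\end{proof}

\end{document}
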